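\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\QLi}{QLi}
\DeclareMathOperator{\Corr}{Cor}
\DeclareMathOperator{\Lie}{Lie}

\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\gf}{\mathfrak{g}}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title[Conditional reduction of MPLs to polygons]{Conditional reduction of multiple polylogarithms on $\Mf_{0,N}$ to polygons, in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study multiple polylogarithms on $\Mf_{0,N}$ whose $r$-th iterated truncated cobracket vanishes. Whatever its weight, such a function is a sum of functions of at most $2r+2$ of the $N$ points. For $r\ge2$ and weight greater than $3r$, the part that needs all $2r+2$ points is a combination of Rudenko's quadrangular polylogarithms. For $r=2$ this holds in every weight and gives a reduction to functions of two variables, as Goncharov's Depth Conjecture predicts.
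\end{abstract}

\maketitle

\section{Introduction}

Goncharov's Depth Conjecture \cite[Conjecture~7.6]{Go} asserts that a combination of multiple polylogarithms has depth at most $r$ exactly when its $r$-th iterated truncated cobracket vanishes. In weight~4 it was proved by Gangl \cite{Ga}, and again by Goncharov and Rudenko \cite{GR} from their identity $\Qb_4$. Charlton, Gangl and Radchenko \cite{CGR} found polygonal analogues of $\Qb_4$ in weights 5, 6 and~7. They singled out as the next task the \emph{conditional} reductions, those which hold only when a cobracket vanishes.

The unconditional part of the conjecture is Rudenko's theorem \cite{Ru} that depth $\lfloor n/2\rfloor$ suffices in weight~$n$. Its proof uses the quadrangular polylogarithms $\QLi_n$, which Matveiakin and Rudenko \cite{MR} later characterised by cluster adjacency. On the conditional side, the reduction from depth~3 to depth~2 in weight~6 is due to Matveiakin and Rudenko \cite{MR} and Charlton \cite{Ch}. Over quadratically closed fields the conjecture follows from its depth one case \cite{CGRR}.

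A multiple polylogarithm of depth $r$ is a function of $r$ variables. So the conjecture predicts that the vanishing of the $r$-th cobracket bounds the number of variables, independently of the weight. We prove such a bound for all iterated integrals on the moduli spaces $\Mf_{0,N}$, for every $N$, every $r$ and every weight. The functions in question are sums of functions of at most $2r+2$ points, that is, of $2r-1$ variables (Theorem~\ref{thm:points}). The number $2r+2$ is optimal, and in weight greater than $3r$ we determine what attains it: for $r\ge2$ there is one function for each $(2r+2)$-gon, namely its quadrangular polylogarithm (Theorem~\ref{thm:polygons}). Thus the polygons are forced by the cobracket condition alone, with no cyclic order or adjacency assumed. For $r=2$ there is no restriction on the weight, and we obtain exactly the predicted number of variables (Corollary~\ref{cor:variables}).

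We do not prove the Depth Conjecture. Our results concern functions of independent points, and the functions of few points that remain are not shown to have small depth; see Remark~\ref{rem:limits}.

The proofs take place in the Lie algebra of the pure braid group, filtered by the lower central series of its commutator subalgebra. The first quotient of this filtration was computed by Cohen and Suciu \cite{CS}, and the case $r=1$ of Theorem~\ref{thm:points} is essentially their result. We also use a rational Lie algebra version of the comparison of Brunnian braids on the sphere and on the disc, due to Berrick, Cohen, Wong and Wu \cite{BCWW}.

\section{Levels and quadrangular polylogarithms on $\Mf_{0,N}$}
\label{sec:notation}

All vector spaces are over $\Q$. For a finite set $S$, let $\pf_S$ be the graded Lie algebra with generators $t_{ab}=t_{ba}$ of degree one, for $a\neq b$ in $S$, and relations
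\[
[t_{ab},t_{cd}]=0,\qquad [t_{ab},t_{ac}+t_{bc}]=0\qquad(a,b,c,d\text{ distinct}).
\]
Let $\tf_S$ be its quotient by the relations $\sum_b t_{ab}=0$ for $a\in S$. For $U\subset S$ there are forgetful maps $\pf_S\to\pf_U$ and $\tf_S\to\tf_U$, which kill the generators having an index outside $U$. We use two standard facts (see \cite{Ko}).
\begin{enumerate}
\item[(P1)] For $a\in S$, the kernel of $\pf_S\to\pf_{S\smallsetminus a}$ is the free Lie algebra on the $t_{ab}$, $b\ne a$. If $|S|\ge4$, the kernel of $\tf_S\to\tf_{S\smallsetminus a}$ is the quotient of this free Lie algebra by the relation $\sum_bt_{ab}=0$.
\item[(P2)] For any point $\infty\in S$, the map $\pf_{S\smallsetminus\infty}\to\tf_S$ is an isomorphism in degrees $\ge2$.
\end{enumerate}

Let $L_n(S)$ be the dual of the degree $n$ part of $\tf_S$. By Chen's theory, this is the space of weight $n$ multiple polylogarithms on $\Mf_{0,S}$ modulo products and constants (see \cite{Br}). Throughout, $n\ge2$. An element of $L_n(S)$ is a \emph{function of $k$ points} if it is pulled back from $L_n(U)$ for some $U\subset S$ with $|U|=k$. It then depends on $k-3$ variables.

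In $\pf_S$ or $\tf_S$, let $\Gamma^1$ be the part of degree $\ge2$, and put $\Gamma^{l+1}=[\Gamma^l,\Gamma^1]$. The truncated cobracket is dual to the bracket of $\Gamma^1$. So the $r$-th iterated truncated cobracket of $f\in L_n(S)$ vanishes if and only if
\[
f(\Gamma^{r+1})=0 .
\]
We then say that $f$ has \emph{level at most $r$}. A combination of multiple polylogarithms of depth at most $r$ has level at most $r$ \cite[Proposition~4.1]{MR}. Since we ignore constants, having level at most $r$ is a weaker hypothesis than the one in the Depth Conjecture.

Next we recall what we need about correlators, from \cite[\S2.1 and \S3.1]{MR}. The correlator $\Corr(x_{a_0},\dots,x_{a_n})$ defines a functional on the degree $n$ part of $\pf_S$. It is cyclically symmetric and factors through $\pf_{\{a_0,\dots,a_n\}}$. As a function of $x_{a_0}$ it is an iterated integral, which means the following.
\begin{enumerate}
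\item[(P3)] Suppose that $a_0\notin\{a_1,\dots,a_n\}$. The value of $\Corr(x_{a_0},\dots,x_{a_n})$ on a Lie polynomial in the letters $X_b=t_{a_0b}$ is the coefficient of $X_{a_1}\cdots X_{a_n}$, up to a sign depending only on $n$.
\end{enumerate}

A \emph{polygon} on a set $U$ is a cyclic order on $U$, taken up to reversal. Any two of its vertices form either a side or a diagonal. Let $|U|=2l+2$ with $l\ge1$. For each of the $(2l+1)!/2$ polygons $h$ on $U$ we fix a consecutive numbering $0,\dots,2l+1$ of the vertices. The quadrangular polylogarithm is
\begin{equation}\label{eq:QLi}
\QLi_n(h)=(-1)^{l+1}\sum(-1)^{e}\,\Corr(x_{i_0},\dots,x_{i_n}).
\end{equation}
The sum is over sequences $0\le i_0\le\dots\le i_n\le 2l+1$ which meet each pair $\{2i,2i+1\}$ and repeat no even number, and $e$ is the number of even entries \cite[\S3.2]{MR}. Rudenko's quadrangulation formula \cite[Theorem~1.2]{Ru} gives the following.
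\begin{enumerate}
\item[(P4)] The function $\QLi_n(h)$ is a combination of multiple polylogarithms of depth at most $l$ whose arguments are products of cross-ratios. In particular it lies in $L_n(U)$ and has level at most~$l$.
\end{enumerate}

\section{Reduction to $2r+2$ points}
\label{sec:points}

\begin{Thm}\label{thm:points}
Let $r\ge1$ and $n\ge2$. Every element of $L_n(S)$ of level at most $r$ is a sum of functions of at most $2r+2$ points.
\end{Thm}

The \emph{support} of a Lie monomial in the $t_{ab}$ is the set of indices occurring in it. The relations of $\pf_S$ respect supports, so $\pf_S$ and each $\Gamma^l$ are direct sums of their parts with a given support. Elements with disjoint supports commute. An element with support $U$ commutes with $\sum_{a\in U}t_{ae}$ for every $e\notin U$.

Let $\gf^l=\Gamma^l/\Gamma^{l+1}$, formed in $\pf_S$, and let $\gf^l_U$ be its part with support $U$. The operators $\operatorname{ad}t_{ab}$ induce commuting derivations of the Lie algebra $\bigoplus_l\gf^l$. This makes each $\gf^l$ a module over the polynomial ring $R=\Q[t_{ab}]$, and we write $t_{ab}\xi$ for $[t_{ab},\xi]$. The module $\gf^1$ is generated by the elements
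\[
\omega_{abc}=[t_{ab},t_{bc}],
\]
which are alternating in $a,b,c$. When the sign is irrelevant we write $\omega_B$, with $B=\{a,b,c\}$. The next lemma is the part of the computation of Cohen and Suciu \cite{CS} that we need.

\begin{Lem}\label{lem:chen}
We have $\gf^1_U=0$ for $|U|>4$. For $I=\{a,b,c,d\}$ the following hold.
\begin{enumerate}
\item[(i)] $t_{ad}\,\omega_{abc}=\pm t_{bc}\,\omega_{abd}$.
\item[(ii)] On $\gf^1_I$ we have $t_{ad}+t_{bd}+t_{cd}=0$ and $t_{ad}=t_{bc}$.
\item[(iii)] The space $\gf^1_I$ is spanned by the elements $t_{ad}^it_{bd}^j\,\omega_{abc}$ with $i+j\ge1$, and $\gf^1_I=t_{ad}\gf^1_{\{a,b,c\}}+t_{bd}\gf^1_{\{a,b,c\}}$.
\end{enumerate}
\end{Lem}

\begin{proof}
As $t_{ad}$ commutes with $t_{bc}$, we have $[t_{ad},[t_{ab},t_{bc}]]=[[t_{ad},t_{ab}],t_{bc}]$, which is (i). Applying (i) repeatedly, we can write $t_{ad}\omega_{abc}$ as $\pm t_{yz}\omega_{I\smallsetminus z}$ for any prescribed $z\in I$ and a suitable $y\in I$.

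For $e\notin I$, the generator $t_{ze}$ kills $\omega_{I\smallsetminus z}$. So $t_{ad}\omega_{abc}$ is killed by every generator with an index outside $I$. Since generators with both indices outside $\{a,b,c\}$ kill $\omega_{abc}$, this gives the first assertion.

Likewise $\sum_{y\in I\smallsetminus z}t_{yz}$ kills $\omega_{I\smallsetminus z}$, and hence kills $\gf^1_I$, for each $z\in I$. These four linear relations imply (ii). Finally, $\gf^1_I$ is generated by $t_{ad}\omega_{abc}$, $t_{bd}\omega_{abc}$ and $t_{cd}\omega_{abc}$ under the generators with indices in $I$, so (iii) follows from (ii).
\end{proof}

\begin{Prop}\label{prop:support}
We have $\gf^l_U=0$ for $|U|>2l+2$. If $|U|=2l+2$ and $l\ge2$, then $\gf^l_U$ is spanned by brackets $[\xi,\mu]$ of the following form, where $U=W\sqcup B$, $B=\{a,b,c\}$ and $v\in W$:
\begin{equation}\label{eq:span}
\xi\in\gf^{l-1}_{W\cup a},\qquad \mu\in\gf^1_B\ \text{ or }\ \mu\in\gf^1_{B\cup v}.
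\end{equation}
\end{Prop}

\begin{proof}
We use induction on $l$, starting from Lemma~\ref{lem:chen}. The space $\gf^l_U$ is spanned by brackets $[\xi,\mu]$ with $\xi\in\gf^{l-1}_V$ and $\mu\in\gf^1_I$, where $V\cup I=U$, $V\cap I\ne\emptyset$ and $|I|\le4$.

Suppose that $B=I\smallsetminus V$ has three elements, so that $I=B\cup d$ with $d\in V$. By Lemma~\ref{lem:chen}(iii) we may take $\mu=t_{ad}\mu'$ with $a\in B$ and $\mu'\in\gf^1_B$. Then $[\xi,\mu']=0$, and so
\[
[\xi,t_{ad}\mu']=-[t_{ad}\xi,\mu'].
\]
On the right, the second entry adds only two points to the support of the first. Hence we may always assume $|I\smallsetminus V|\le2$. By induction $|V|\le 2l$, and both assertions follow.
\end{proof}

In particular, an element of $\pf_S$ whose support has more than $2r+2$ points lies in $\Gamma^{r+1}$. To pass to $\tf_S$ without losing a point, we use the Lie algebra form of the simplicial argument of \cite{BCWW}. Call $\xi\in\tf_S$ \emph{Brunnian} if its image in $\tf_{S\smallsetminus a}$ is zero for every $a\in S$.

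\begin{Lem}\label{lem:brunnian}
Let $|S|\ge4$ and $n\ge3$. Every Brunnian element of $\tf_S$ of degree $n$ lifts to an element of $\pf_S$ with support $S$.
\end{Lem}

\begin{proof}
Write $S=\{0,\dots,p\}\cup\infty$ and $X_a=t_{a\infty}$. The spaces $E_p=\bigoplus_{a=0}^p\Q X_a$, viewed as spaces of functions on $\{0,\dots,p\}$, form an acyclic simplicial vector space whose $a$-th face map sets $X_a=0$. The quotient $K_p=E_p/\Q\sum_aX_a$ has homotopy $\Q$ in degree one and zero elsewhere.

By (P1), a Brunnian element $\xi$ is an element of $\Lie_n(K_p)$ killed by all face maps, that is, a cycle in the Moore complex of $\Lie_n(K)$. In characteristic zero $\Lie_n(K)$ is a direct summand of $K^{\otimes n}$. By the Eilenberg--Zilber theorem, its homotopy is the length $n$ part of the free graded Lie algebra on one odd generator. This vanishes for $n\ge3$, so $\xi$ is a boundary.

The map $\Lie_n(E)\to\Lie_n(K)$ is surjective on Moore complexes, hence on boundaries. So $\xi$ lifts to a cycle in $\Lie_n(E_p)\subset\pf_S$. A cycle vanishes when any one $X_a$ is set to zero, so it has support $S$.
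\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
The space $L_2(S)$ is spanned by dilogarithms of cross-ratios, so let $n\ge3$. By duality we must show the following: if $\xi\in\tf_S$ has degree $n$ and maps to zero in $\tf_V$ whenever $|V|\le2r+2$, then $\xi\in\Gamma^{r+1}$.

Choose $\infty\in S$. Using (P2), write $\xi=\sum_U\xi_U$ according to supports $U\subset S\smallsetminus\infty$. The image of $\xi$ in $\tf_{U\cup\infty}$ is $\sum_{U'\subset U}\xi_{U'}$, so $\xi_U=0$ for $|U|\le2r+1$. For $|U|>2r+2$ we have $\xi_U\in\Gamma^{r+1}$ by Proposition~\ref{prop:support}. For $|U|=2r+2$, the element $\xi_U$ is the image of $\xi$ in $\tf_{U\cup\infty}$ and is therefore Brunnian. By Lemma~\ref{lem:brunnian} it lifts to an element whose support has $2r+3$ points, so it also lies in $\Gamma^{r+1}$.
\end{proof}

\section{Reduction to polygons}
\label{sec:polygons}

We now determine the functions of level at most $r$ that need $2r+2$ points.

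\begin{Thm}\label{thm:polygons}
Suppose that $r=2$ and $n\ge2$, or that $r\ge3$ and $n\ge3r+1$. Then every $f\in L_n(S)$ of level at most $r$ has the form
\[
f=\sum_hc_h\QLi_n(h)+(\text{functions of at most $2r+1$ points}),\qquad c_h\in\Q,
\]
where $h$ runs over the polygons on the $(2r+2)$-element subsets of $S$.

For any $r\ge1$ and $n\ge2r+3$, the functions $\QLi_n(h)$ of these polygons are linearly independent modulo functions of at most $2r+1$ points. In particular, the bound in Theorem~\ref{thm:points} is optimal.
\end{Thm}

For $|U|=2l+2$ we put $G_U=\gf^l_U$, and we write $G_U(m)$ for its part of degree $2l+m$. By (P1), $G_U(m)=0$ for $m\le0$. In this section $G_U$ is regarded as a module over the polynomial ring in the $t_{ab}$ with $a,b\in U$.

\begin{Prop}\label{prop:vertex}
Let $|U|=2l+2$ and $v\in U$. Then $\sum_{w\in U\smallsetminus v}t_{vw}$ kills $G_U$, and
\[
G_U=\sum_{w\in U\smallsetminus v}t_{vw}\,\gf^l_{U\smallsetminus v}.
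\]
\end{Prop}

\begin{proof}
For $l=1$ this is Lemma~\ref{lem:chen}. Let $l\ge2$, and use the notation of \eqref{eq:span}.

For $w,w'\in W$ we have $t_{aw}\omega_B=-(t_{bw}+t_{cw})\omega_B$ and $t_{ww'}\omega_B=0$. So $\mu=P\omega_B$, where $P$ is a polynomial in generators having $b$ or $c$ as an index. These generators kill $\xi$, by Proposition~\ref{prop:support}. Hence $[\xi,\mu]=P[\xi,\omega_B]$, and the module $G_U$ is generated by the elements $[\xi,\omega_B]$. We show that these lie in $\sum_wt_{vw}\gf^l_{U\smallsetminus v}$.

Suppose that $v\in W$. By induction $\xi=\sum_wt_{vw}\eta_w$, with $\eta_w$ of support $(W\cup a)\smallsetminus v$. The sum of the generators $t_{vw}$ occurring here kills each $\eta_w$, so we may eliminate $w=a$. The remaining $t_{vw}$ kill $\omega_B$, and so $[\xi,\omega_B]=\sum_wt_{vw}[\eta_w,\omega_B]$.

Suppose that $v\in B$. By induction we may take $\xi=t_{aw}\eta$ with $w\in W$ and $\eta\in\gf^{l-1}_W$. Then $[\xi,\omega_B]=-[\eta,t_{aw}\omega_B]$. Put $B'=(B\cup w)\smallsetminus v$. By Lemma~\ref{lem:chen}(iii), $t_{aw}\omega_B$ is a combination of the elements $t_{vy}\omega_{B'}$ with $y\in B\smallsetminus v$. As $t_{vy}\eta=0$, we have $[\eta,t_{vy}\omega_{B'}]=t_{vy}[\eta,\omega_{B'}]$, which has the required form.

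Thus, for every $v$, the subspace $\sum_wt_{vw}\gf^l_{U\smallsetminus v}$ generates $G_U$. Since $\sum_wt_{vw}$ kills $\gf^l_{U\smallsetminus v}$, it kills $G_U$. Using this relation at the vertex $w$, we see that $t_{vw}$ acts on $G_U$ as $-\sum_{y\ne v,w}t_{wy}$. So the subspace is already a submodule.
\end{proof}

\subsection{The functional of a polygon}

Let $h$ be a polygon on $U$, with vertices numbered $0,\dots,2l+1$. By (P1), an element $\xi\in\pf_U$ with support $U$ is a Lie polynomial in the letters $X_i=t_{0i}$, and each of its words contains every letter. Let $q_h(\xi)$ be the sum of the coefficients in $\xi$ of the words
\begin{equation}\label{eq:words}
X_1^{m_1}\,X_2\,X_3^{m_3}\,X_4\cdots X_{2l}\,X_{2l+1}^{m_{2l+1}},\qquad m_1,m_3,\dots,m_{2l+1}\ge1 .
\end{equation}

\begin{Lem}\label{lem:q}
Let $\xi\in\pf_U$ have support $U$ and degree $n$.
\begin{enumerate}
\item[(i)] The value of $\QLi_n(h)$ on $\xi$ is $\pm q_h(\xi)$. Hence $q_h$ defines a functional on $G_U$.
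\item[(ii)] If $\{a,b\}$ is a side of $h$, then $q_h(t_{ab}\xi)=\pm q_h(\xi)$. If it is a diagonal, then $q_h(t_{ab}\xi)=0$.
\item[(iii)] Let $n=2l+1$, and read $h$ as $(y_0,\dots,y_n)$ from any vertex in either direction. Then $q_h(\xi)$ is, up to sign, the coefficient of $t_{y_0y_1}\cdots t_{y_0y_n}$ in $\xi$, written as a Lie polynomial in the $t_{y_0y_i}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Only those correlators in \eqref{eq:QLi} which contain every index can be nonzero on $\xi$. They all have the same sign, and they correspond by (P3) to the words \eqref{eq:words}. Together with (P4) this gives (i).

For $n=2l+1$ there is only one such correlator. So (iii) follows from its cyclic symmetry, from (P3), and from the fact that reversing all words multiplies a homogeneous Lie polynomial by a sign.

For (ii), first note that $t_{0b}\xi=X_b\xi-\xi X_b$. The value of $q_h$ on this is $q_h(\xi)$ for $b=1$, it is $-q_h(\xi)$ for $b=2l+1$, and it is zero otherwise. For $a,b\ne0$, the generator $t_{ab}$ acts as the derivation
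\[
X_a\mapsto[X_a,X_b],\qquad X_b\mapsto[X_b,X_a],\qquad X_c\mapsto0\quad(c\ne a,b).
\]
So in every word of $t_{ab}\xi$ some $X_a$ is next to some $X_b$. This does not happen in \eqref{eq:words} if $\{a,b\}$ is a diagonal. Let $\{a,b\}$ be a side, with $a$ even. Then a word \eqref{eq:words} has exactly one such adjacent pair, and it can arise only from the word with that $X_a$ deleted or with that $X_b$ deleted. The first of these lacks $X_a$, so it does not occur in $\xi$. The second contributes with sign $+$ for $b=a+1$ and with sign $-$ for $b=a-1$. Summing over the words gives $\pm q_h(\xi)$.
\end{proof}

Let $q\colon G_U(m)\to\Q^{(2l+1)!/2}$ be the map with components $q_h$.

\begin{Lem}\label{lem:eta}
Let $h$ be a polygon on $U$, let $a\in U$, and let $m\ge3$. There is an element $\eta\in\gf^l_{U\smallsetminus a}$ of degree $2l+m-1$ such that, for all $y\in U\smallsetminus a$ and all polygons $h'$,
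\[
q_{h'}(t_{ay}\eta)\ne0\iff h'=h\text{ and $y$ is a neighbour of $a$ in $h$.}
\]
In particular $q$ is surjective on $G_U(m)$.
\end{Lem}

\begin{proof}
Read $h$ as $(w,a,w',y_2,\dots,y_{2l})$ and put
\[
\eta_0=[\dots[[t_{ww'},t_{wy_2}],t_{wy_3}],\dots,t_{wy_{2l}}].
\]
Its support has $2l+1$ points, so it lies in $\Gamma^l$ by Proposition~\ref{prop:support}. Its only word beginning with $t_{ww'}$ is $t_{ww'}t_{wy_2}\cdots t_{wy_{2l}}$. Consider the polygons $h'$ in which the neighbours of $a$ are $w$ and $w'$. By Lemma~\ref{lem:q}(iii), $h$ is the only one of them with $q_{h'}(t_{aw}\eta_0)\ne0$.

For $z\ne a$ put $s_z=-\sum_{y\in U\smallsetminus\{a,z\}}t_{zy}$. By Proposition~\ref{prop:vertex}, $s_z$ acts on $G_U$ as $t_{az}$. Take $\eta=s_w^{m-2}s_{w'}\eta_0$. Then
\[
t_{ay}\eta=t_{aw}^{m-2}t_{aw'}(t_{ay}\eta_0)=t_{ay}t_{aw}^{m-3}t_{aw'}(t_{aw}\eta_0).
\]
Apply Lemma~\ref{lem:q}(ii). The first expression shows that $q_{h'}(t_{ay}\eta)=0$ unless the neighbours of $a$ in $h'$ are $w$ and $w'$. In that case the second expression gives the claim.
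\end{proof}

\subsection{Flips and the reduction from $2r+2$ points to $2r+1$}

The main step is to show that the polygons detect all of $G_U(m)$.

\begin{Prop}\label{prop:injective}
Let $|U|=2l+2$. The map $q$ is injective on $G_U(m)$ if $l=2$, and also if $l\ge3$ and $m\ge l+1$.
\end{Prop}

\begin{proof}
The case $m=1$ follows from Lemma~\ref{lem:q}(iii), so let $m\ge2$. We use induction on $l$. We will show that $G_U(m)$ is spanned by one element for each polygon. For $m\ge3$ this suffices, since $q$ is surjective.

\smallskip\noindent
\emph{Step 1: relations.} Let $U=W\sqcup B$ with $B=\{a,b,c\}$, and let $\eta\in\gf^{l-1}_W$. Then $[\eta,\omega_B]=0$. Apply to this a monomial $P$ in the generators $t_{yw}$ with $y\in B$ and $w\in W$. The Leibniz rule gives
\begin{equation}\label{eq:leibniz}
\sum_{P=P'P''}c_{P',P''}\,[P'\eta,P''\omega_B]=0,
\end{equation}
where the $c_{P',P''}$ are products of binomial coefficients. By Proposition~\ref{prop:support}, $P'\eta=0$ if $P'$ involves two different points of $B$, and $P''\omega_B=0$ if $P''$ involves two different points of $W$. For distinct $v,w,w'\in W$ and $i,j\ge1$ we therefore obtain
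\begin{align}
[t_{aw}\eta,\;t_{bv}^i\omega_B]&=-[t_{bv}^i\eta,\;t_{aw}\omega_B],\label{eq:flip}\\
[t_{aw}\eta,\;t_{bv}^it_{cv}^j\omega_B]&=0,\label{eq:zero1}\\
[t_{aw}t_{aw'}\eta,\;t_{bv}\omega_B]&=0.\label{eq:zero2}
\end{align}

\smallskip\noindent
\emph{Step 2: a spanning set.} We claim that $G_U(m)$ is spanned by the brackets
\begin{equation}\label{eq:ears}
[\xi,\;t_{bv}\omega_B],\qquad \xi\in G_{W\cup a}(m-1),\quad v\in W,
\end{equation}
for all choices of $B$ and of its labelling $a,b,c$. Start with a bracket $[\xi,\mu]$ as in \eqref{eq:span}.

First let $\mu\in\gf^1_{B\cup v}$. By Lemma~\ref{lem:chen}(iii) we may take $\mu=t_{bv}^it_{cv}^j\omega_B$ with $i+j\ge1$. By Proposition~\ref{prop:vertex} we may take $\xi=t_{aw}\eta$, and we may assume $w\ne v$ because $\sum_{w\in W}t_{aw}\eta=0$. If $i,j\ge1$, the bracket vanishes by \eqref{eq:zero1}. Otherwise \eqref{eq:flip} turns it into a bracket of the form \eqref{eq:ears}.

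Next let $\mu=\omega_B$, so that $\xi\in G_{W\cup a}(m)$. This space is spanned by elements $t_{aw}t_{aw'}\eta$ with $w\ne w'$ and $\eta\in\gf^{l-1}_W$. For $l=2$ this follows from Lemma~\ref{lem:chen}, since $m\ge2$. For $l\ge3$ it follows from Lemmas~\ref{lem:q}(ii) and~\ref{lem:eta} and the induction hypothesis, since $m-1\ge3$. Now \eqref{eq:leibniz} with $P=t_{aw}t_{aw'}$ expresses $[t_{aw}t_{aw'}\eta,\omega_B]$ through brackets of the kind just treated.

Finally let $\mu\in\gf^1_B$ be arbitrary, and take $\xi=t_{aw}\eta$. Then $[\xi,\mu]=-[\eta,t_{aw}\mu]$. By Lemma~\ref{lem:chen}(iii), $t_{aw}\mu$ is a combination of elements $P\omega_B$, with $P$ a monomial in the $t_{yw}$, $y\in B$. By \eqref{eq:leibniz}, $[\eta,P\omega_B]$ is a combination of brackets $[P'\eta,P''\omega_B]$ with $P'\ne1$. These belong to the first two cases, and the claim follows.

\smallskip\noindent
\emph{Step 3: the case $l=2$.} Write $W=\{v,w,w'\}$. By Lemma~\ref{lem:chen}, the space $G_{W\cup a}(m-1)$ is spanned by $t_{aw}^{m-1}\omega_W$, by $t_{aw'}^{m-1}\omega_W$ and by elements $t_{aw}t_{aw'}\eta$. In view of \eqref{eq:zero2}, $G_U(m)$ is spanned by the elements
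\[
E_m=[t_{aw}^{m-1}\omega_W,\;t_{bv}\omega_B].
\]
We attach $E_m$ to the hexagon $h=(w',w,a,c,b,v)$ and its side $\{c,b\}$. Reading $h$ in the other direction replaces the two entries by $t_{vw'}^{m-1}\omega_{aww'}$ and $t_{ca}\omega_{vbc}$. By Lemma~\ref{lem:chen} these agree with the original entries up to sign. So $\pm E_m$ depends only on the hexagon and the side.

Take $\eta=t_{vw'}^{m-2}\omega_W$. By Lemma~\ref{lem:chen}(ii),
\[
t_{aw}\eta=t_{aw}^{m-1}\omega_W,\qquad t_{bv}\eta=t_{bv}(-t_{bv}-t_{bw'})^{m-2}\omega_W.
\]
So \eqref{eq:flip}, followed by \eqref{eq:zero2} with $(a,w)$ and $(b,v)$ interchanged, gives
\[
E_m=\pm[t_{bv}^{m-1}\omega_W,\;t_{aw}\omega_B].
\]
This is the element attached to $h$ and the adjacent side $\{a,c\}$. Hence, up to sign, $E_m=E_m(h)$ depends only on $h$. This settles $m\ge3$.

It remains to treat $m=2$. The generators $t_{yz}$ with $y\in\{w,w'\}$ and $z\in\{b,c\}$ kill both entries of $E_m$, by Lemma~\ref{lem:chen}. Varying the side, we find that $t_{yz}E_m(h)=0$ for every diagonal $\{y,z\}$ of $h$. Any other hexagon $h'$ has one of these diagonals as a side, so $q_{h'}(E_m(h))=0$ by Lemma~\ref{lem:q}(ii). Surjectivity for $m=3$ then forces $q_h(E_3(h))\ne0$. Since $E_3(h)=\pm t_{aw}E_2(h)$, we also have $q_h(E_2(h))\ne0$. So $q$ is injective for $m=2$ as well.

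\smallskip\noindent
\emph{Step 4: the case $l\ge3$.} Let $V$ have $2l$ elements. By induction and Lemma~\ref{lem:eta}, $q$ is bijective on $G_V(m-1)$ and on $G_V(m)$. Let $\{e_g\}$ be the basis of $G_V(m-1)$ dual to the functionals $q_g$, where $g$ runs over the polygons on $V$. By Lemma~\ref{lem:q}(ii), the line $\Q e_g$ is the common kernel of the $t_{yz}$ for the diagonals $\{y,z\}$ of $g$. So this line does not depend on the numberings we chose.

By Step~2, $G_U(m)$ is spanned by the brackets $[e_g,t_{bv}\omega_B]$, where $g$ is a polygon on $W\cup a$. Choose $\eta\in\gf^{l-1}_W$ by Lemma~\ref{lem:eta}, applied to $g$, $a$ and $m-1$. Then $t_{ay}\eta$ is a nonzero multiple of $e_g$ if $y$ is a neighbour of $a$ in $g$, and is zero otherwise. The same holds for $t_{by}\eta$ and $e_{g'}$, where $g'$ is $g$ with $a$ renamed $b$. Let $w\ne v$ be a neighbour of $a$ in $g$. By \eqref{eq:flip},
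\begin{equation}\label{eq:move}
\Q\,[e_g,\;t_{bv}\omega_B]=\Q\,[t_{bv}\eta,\;t_{aw}\omega_B].
\end{equation}
The right-hand side vanishes unless $v$ is the other neighbour of $a$.

So let $g=(\dots,w,a,v,\dots)$, and let $h=(\dots,w,a,c,b,v,\dots)$ be the polygon on $U$ obtained by inserting $c$ and $b$. Since $t_{bv}\omega_{abc}=\pm t_{ca}\omega_{vbc}$, the left-hand side of \eqref{eq:move} depends only on $h$ and its side $\{c,b\}$. The right-hand side is $\Q\,[e_{g'},t_{aw}\omega_B]$, which is the space attached to $h$ and the adjacent side $\{a,c\}$. Hence all sides of $h$ give the same space, of dimension at most one. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygons}]
As before we may assume $n\ge3$, and we argue by duality. Let $\xi\in\tf_S$ have degree $n$. Suppose that it maps to zero in $\tf_V$ whenever $|V|\le2r+1$, and that it is killed by $\QLi_n(h)$ for every $(2r+2)$-gon $h$. We must show that $\xi\in\Gamma^{r+1}$.

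Write $\xi=\sum_U\xi_U$ with $U\subset S\smallsetminus\infty$, as in the proof of Theorem~\ref{thm:points}. Then $\xi_U=0$ for $|U|\le2r$, and $\xi_U\in\Gamma^{r+1}$ for $|U|>2r+2$.

Let $|U|=2r+1$. Then $\xi_U$ is the image of $\xi$ in $\tf_{U\cup\infty}$, and it is Brunnian. By Lemma~\ref{lem:brunnian} it lifts to an element with support $U\cup\infty$, which lies in $\Gamma^r$ by Proposition~\ref{prop:support}. This lift is killed by $q_h$ for all polygons $h$ on $U\cup\infty$, by Lemma~\ref{lem:q}(i). So it lies in $\Gamma^{r+1}$ by Proposition~\ref{prop:injective}, and hence so does $\xi_U$.

Let $|U|=2r+2$, and let $h$ be a polygon on $U$. The functional $\QLi_n(h)$ kills $\Gamma^{r+1}$, and it kills $\xi_{U'}$ whenever $U'\not\subset U$. As it kills $\xi$, it also kills $\xi_U$. So $\xi_U\in\Gamma^{r+1}$, again by Proposition~\ref{prop:injective}. This proves the first assertion.

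Now let $n\ge2r+3$, and let $h$ be a polygon on $U\subset S$ with $|U|=2r+2$. Lemma~\ref{lem:eta} gives an element of $\pf_S$ of degree $n$ and support $U$ on which $\QLi_n(h)$ is nonzero and $\QLi_n(h')$ vanishes for all other polygons $h'$ on $U$. Every function pulled back from a set not containing $U$ vanishes on this element too. This proves the linear independence.
\end{proof}

\section{Consequences for the Depth Conjecture}

\begin{Cor}\label{cor:variables}
Let $f$ be a multiple polylogarithm of weight $n$ on $\Mf_{0,N}$ whose $r$-th iterated truncated cobracket vanishes. Modulo products and constants, $f$ is a sum of functions of at most $2r-1$ variables, evaluated at products of cross-ratios. If $r\ge2$ and $n>3r$, then $2r-2$ variables suffice. If $r=2$, then two variables suffice in every weight.
\end{Cor}

\begin{proof}
A function of $k$ points depends on $k-3$ cross-ratios. By (P4), the quadrangular polylogarithm of a $(2r+2)$-gon is a sum of functions of at most $r$ variables. Now apply Theorems~\ref{thm:points} and~\ref{thm:polygons}.
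\end{proof}

For the last statement we keep the constants and work with Hodge multiple polylogarithms modulo products, as in \cite{Ru}.

\begin{Cor}
Fix $n$ and $r$. Suppose that every weight $n$ multiple polylogarithm on $\Mf_{0,2r+3}$ with vanishing $r$-th iterated truncated cobracket has depth at most $r$. Then the same holds on $\Mf_{0,N}$ for all $N$.
\end{Cor}

\begin{proof}
Place one point of $S$ at $\infty$. For each other point $a$, the specialisation $x_a\to\infty$ is an endomorphism $\sigma_a$ of the Lie coalgebra spanned by the correlators of the finite points. Modulo constants, it is dual to the projection of $\pf_{S\smallsetminus\infty}$ onto the supports not containing $a$.

For $U\subset S\smallsetminus\infty$, let $\pi_U$ be the product, in a fixed order of the points, of the operators $1-\sigma_a$ for $a\in U$ and $\sigma_a$ for $a\notin U$. Then $f=\sum_U\pi_Uf$. If the $r$-th iterated truncated cobracket of $f$ vanishes, then so does that of each $\pi_Uf$. Modulo constants, $\pi_Uf$ is the component of $f$ with support $U$. So it is a function on $\Mf_{0,U\cup\infty}$, and by Proposition~\ref{prop:support} it is constant if $|U|>2r+2$. Thus every $\pi_Uf$ is a function of at most $2r+3$ points, and the hypothesis applies to it.
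\end{proof}

\begin{Rem}\label{rem:limits}
Three questions are left open.
\begin{enumerate}
\item For $r\ge3$ we do not know whether Theorem~\ref{thm:polygons} holds in the weights $2r+2\le n\le3r$. We also do not know whether the remaining functions of at most $2r+1$ points reduce to $r$ variables.
\item A function of $r$ variables need not have depth $r$. Even for $r=2$, a further argument is needed to pass from Corollary~\ref{cor:variables} to the Depth Conjecture on $\Mf_{0,N}$.
\item Every multiple polylogarithm is a specialisation of one on some $\Mf_{0,N}$, but its cobracket may vanish only after specialising. This is the case for the conjectured five-term reduction in weight~5, which is not covered here.
\end{enumerate}
\end{Rem}

\end{document}
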